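\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\shF}{\mathcal{F}}
\newcommand{\shT}{\mathcal{T}}
\newcommand{\maxid}{\mathfrak{m}}
\newcommand{\idp}{\mathfrak{p}}
\newcommand{\idq}{\mathfrak{q}}
\newcommand{\idb}{\mathfrak{b}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\red}{{\operatorname{red}}}
\newcommand{\ra}{\rightarrow}
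\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Calabi--Yau fibrations in large characteristic]
{Calabi--Yau fibrations in large characteristic have normal general fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14D06, 14G17, 14J32, 14E30}

\begin{abstract}
We show that a fibration with canonical singularities and numerically trivial
relative canonical class has normal general fibers, once the characteristic exceeds a bound
that depends only on the fiber dimension. This extends to all dimensions the fact that
quasielliptic fibrations exist only in small characteristics. It follows from an inequality
for canonical divisors of inseparable coverings, which also gives
semistability for the tangent bundles of Calabi--Yau varieties in large characteristic.
\end{abstract}

\maketitle
\tableofcontents
\renewcommand{\labelenumi}{(\roman{enumi})}

\section*{Introduction}

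This paper concerns fibrations in characteristic $p>0$ whose fibers have numerically trivial
canonical class. The general fiber may be nonnormal or even nonreduced, although the total space is smooth.
We show that in each fiber dimension this happens for only finitely many primes.

The model is the case of curves. A regular curve of genus one is smooth for $p\geq 5$.
This goes back to Tate \cite{Tate} for geometrically reduced curves; see \cite{Tanaka 2021} and \cite{Schroeer 2022}
for the general case. It is the reason why quasielliptic fibrations enter the Enriques
classification only for $p=2,3$.
In higher dimensions, Schr\"oer \cite{Schroeer 2010} bounded the generic embedding dimension of the geometric
generic fiber in terms of the base, and illustrated this with the hypersurfaces
$$
\lambda_0U_0^p+\lambda_1U_1^p+\ldots+\lambda_{n+1}U_{n+1}^p=0.
$$
For generic coefficients they are regular and geometrically nonreduced, and for $p=n+2$ their canonical
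class is trivial. So any bound on the characteristic must grow with the dimension. Our main result
is that such a bound exists:

\begin{maintheorem}
For each $n\geq 1$ there is a number $p_0$ with the following property.
Let $f:X\ra B$ be a projective morphism of relative dimension $n$ with $\O_B=f_*(\O_X)$, between integral normal schemes
of finite type over a perfect field of characteristic $p>p_0$. Suppose that $X$ has canonical singularities
and that $K_X$ is numerically trivial on the generic fiber. Then the fibers over a dense open set of $B$
are geometrically normal.
\end{maintheorem}

The bound involves neither the base nor a polarization. The theorem applies in particular to the Iitaka fibration
of a good minimal model. It is really a statement about varieties over imperfect fields:

\begin{maintheorem}
Let $X$ be a regular projective $K$-scheme of dimension $n$ with $K=H^0(X,\O_X)$ and $K_X\equiv 0$.
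If $K$ has characteristic $p>p_0$, then $X$ is geometrically normal, and in particular geometrically reduced.
\end{maintheorem}

The change of the canonical class under inseparable base change was determined by Tanaka \cite{Tanaka 2018},
Patakfalvi and Waldron \cite{PW}, and Ji and Waldron \cite{JW}.
Their formulas show that an exception to the theorem is geometrically uniruled. This gives no bound on $p$, because
uniruled K3 surfaces exist in arbitrarily large characteristic.
Bounds for del Pezzo surfaces were found in \cite{PW} and \cite{BT}. The closest earlier work
is by Wang and Zhang \cite{WZ}. They prove that regular surfaces with $-K_X$ nef are geometrically integral for $p\geq 7$,
give geometrically nonnormal regular surfaces with $K_X\equiv 0$ for $p=5,7$, and ask whether
normality holds for large $p$. We answer this for $K_X\equiv 0$, in every dimension.

The theorems follow from an inequality for inseparable coverings. In characteristic zero, a finite covering
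can only enlarge the canonical class. In characteristic $p$ it can make it smaller, but not much smaller than zero:

\begin{maintheorem}
Let $n,r\geq 1$, and let $p$ be large in terms of $n$ and $r$.
Let $X$ be a projective variety of dimension $n$ with canonical singularities and pseudoeffective $K_X$,
and $\pi:Y\ra X$ be a finite purely inseparable covering of height one with $Y$ normal.
Then $rK_Y+\pi^*K_X$ is pseudoeffective.
\end{maintheorem}

This is a substitute for Miyaoka's generic semipositivity \cite{Miyaoka} that allows $X$ to be uniruled.
We deduce that \emph{a smooth projective variety with $K_X\equiv 0$ has semistable tangent bundle for every polarization},
if $p$ is large in terms of the dimension. Langer \cite{Langer 2015} proved this for varieties that are not uniruled, with an explicit bound.

The proof uses neither minimal models nor resolution of singularities in characteristic $p$.
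Given a sequence of counterexamples with $p\ra\infty$, we choose big Weil divisors near the boundary of the
pseudoeffective cone. A gap in their successive minima, in the sense of Ambro and Ito \cite{AI}, singles out
subvarieties of bounded degree. These behave as in characteristic zero, and the Cartier operator lifts
adjoint sections from them. On the way we prove two results of independent interest:
a large characteristic analog of Birkar's effective birationality for polarized varieties \cite{Birkar}
(Theorem \ref{effective birationality}), and the fact that rational curves sweeping out a variety with pseudoeffective
canonical class must have large degree (Theorem \ref{no small curves}).

Several ideas are borrowed. Differentiating sections with respect to a general point is due to Ein, K\"uchle and Lazarsfeld \cite{EKL},
and Hwang and Keum \cite{HK} used it to relate small Seshadri constants to fibrations. Producing adjoint sections
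by Frobenius follows Musta\c{t}\u{a} and Schwede \cite{MS}. Our lifting argument combines Schwede's $F$-adjunction \cite{Schwede},
Keeler's use of regularity \cite{Keeler}, and Siu's inductive method \cite{Siu}.
Our bound $p_0$ is not effective, and we make no claim about smoothness of the fibers.

\section{Inseparable coverings}
\label{coverings}

Unless stated otherwise, ground fields have characteristic $p>0$ and finite degree of imperfection.
A \emph{variety} is an integral projective scheme over such a field, and $q$ denotes a power of $p$.

Let $X$ be a normal variety with function field $F$. For a Weil divisor $N$ we regard $H^0(N)$ as a subspace of $F$.
We call $N$ \emph{birational} or \emph{generically finite} if the rational map defined by $H^0(N)$ has this property.
A $\QQ$-divisor, not necessarily $\QQ$-Cartier, is \emph{big} if it is $\QQ$-linearly equivalent to the sum of an ample and an effective one.
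It is \emph{pseudoeffective} if its sum with every big $\QQ$-divisor is big. Both properties can be tested after pullback along a finite surjection of normal varieties,
and generically finite divisors are big. If $D$ is big and $N_j$ are Weil divisors such that the $N_j-jD$ lie in a finite set, then $H^0(N_j)\neq 0$ for large $j$.
We say that $X$ has \emph{canonical singularities} if $K_X$ is $\QQ$-Cartier and $K_{\tilde X}\geq g^*K_X$ for all
birational morphisms $g:\tilde X\ra X$ from normal varieties. Regular varieties have this property.

We use absolute differentials. On the regular locus $\Omega^1_X$ is locally free, and its determinant is isomorphic to the dualizing sheaf.
So we may take $K_X=\dv(\theta)$ for a rational form $\theta\neq 0$ of top degree.
The iterated Cartier operator $g\theta\mapsto\Tr_q(g)\theta$ defines an additive map $\Tr_q:F\ra F$
with $\Tr_q(h^qg)=h\Tr_q(g)$. If $\theta=db_1\wedge\ldots\wedge db_r$ for a $p$-basis $b_1,\ldots,b_r$, then
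$\Tr_q$ sends $(b_1\cdots b_r)^{q-1}$ to $1$, and all other monomials with exponents less than $q$ to $0$.
It maps $\O_X(K_X+qN)$ into $\O_X(K_X+N)$. We recall a standard property:

\begin{lemma}
\label{snc surjective}
Let $\Lambda$ and $B\geq 0$ be $\QQ$-divisors. For all large $q$ such that $q\Lambda-B$ is integral, the map
$\Tr_q:\O_X(K_X+q\Lambda-B)\ra\O_X(K_X+\lceil\Lambda\rceil)$ is surjective at each point where $X$ is regular
and the fractional part of $\Lambda$ has simple normal crossing support.
\end{lemma}

\proof
Let $\maxid$ be the maximal ideal at such a point, and $g$ be an equation for $q(\lceil\Lambda\rceil-\Lambda)+B$.
Surjectivity means $g\notin\maxid^{[q]}$. We have $g=g'\prod y_j^{\lfloor qc_j\rfloor}$ with regular parameters $y_j$ and $c_j<1$,
and the order of $g'$ is bounded independently of $q$ and the point. For large $q$, all exponents in the initial form of $g$ are thus less than $q$.
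\qed

\medskip
A finite surjection $\pi:Y\ra X$ of normal varieties has \emph{height one} if the $p$-th power of each rational function on $Y$ comes from $X$.
The field of constants may grow. The next two facts are known, compare \cite{Ekedahl}, \cite{Tanaka 2018} and \cite{PW}.

\begin{lemma}
\label{height one}
If $\pi:Y\ra X$ has height one, there are Weil divisors $D'$ on $Y$ and $D$ on $X$ with
$\pi^*K_X-K_Y\sim(p-1)D'$ and $pD'\sim\pi^*D$.
\end{lemma}

\proof
Discarding closed sets of codimension two, we may assume that $X$ and $Y$ are regular. Then $\O_Y$ locally
has a $p$-basis over $\O_X$, by \cite{KN}. This gives an exact sequence of locally free sheaves
$$
0\lra\Fr^*\Omega^1_{Y/X}\lra\pi^*\Omega^1_X\lra\Omega^1_Y\lra\Omega^1_{Y/X}\lra 0,
$$
where the first map is $dz\mapsto d(z^p)$. Let $D'$ be a divisor for $\det\Omega^1_{Y/X}$.
The $p$-th powers of its transition functions lie in $\O_X$ and define $D$.
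\qed

\begin{lemma}
\label{conductor}
Let $X$ be a normal variety with $K=H^0(X,\O_X)$ that is not geometrically normal. Then there is a field
$K\subset K_1\subset K^{1/p}$ such that $X\otimes_KK_1$ is integral, and for its normalization $\pi:Y\ra X$ the class
$\pi^*K_X-K_Y$ contains a nonzero effective divisor.
\end{lemma}

\proof
The scheme $X\otimes_KK^{1/p}$ is not normal (\cite{Tanaka 2021}, Proposition 2.10).
Join $K$ to $K^{1/p}$ by extensions of degree $p$, and let $K_1$ be the first field over which normality is lost.
A normal variety stays integral under a purely inseparable extension of degree $p$ of its field of constants
(\cite{Schroeer 2010}, Lemma 1.3). So $X\otimes_KK_1$ is integral. It satisfies $(S_2)$, hence is singular in codimension one.
Its conductor divisor is nonzero, and represents $\pi^*K_X-K_Y$ by duality.
\qed

\section{Sections at the generic point}
\label{generic point}

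Let $X$ be a normal variety of dimension $n\geq 1$ with $K=H^0(X,\O_X)$ and function field $F$.
Let $K'$ be a separable closure of the rational function field $K(\tau_1,\ldots,\tau_n)$, and put
$$
A=F\otimes_KK',\qquad V(N)=H^0(N)\otimes_KK'\subset A.
$$
The ring $A$ is a regular domain, obtained by localization from the normal variety $X\otimes_KK'$.
It is the union of the $V(N)$, and the nonzero elements of $F$ are units in it.
A $p$-basis of $F$ together with the $\tau_i$ is a $p$-basis of $A$. So the form $\theta\wedge d\tau_1\wedge\ldots\wedge d\tau_n$
defines surjections $\Tr_q:A\ra A$, which send $V(K_X+qN)$ into $V(K_X+N)$.

\begin{lemma}
\label{jets}
Let $\idq\subset A$ be an ideal of finite codimension over $K'$. Let $s_i\in V(N_i)$ be finitely many nonzero elements, such that
the points of $\Spec(A/\idq)$ are isolated in their common zero set. Let $\lambda_i>0$ be rational numbers with
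$s_i^{\lceil\lambda_iq\rceil}\in\idq^{[q]}$ for all $q$. If $N$ is a Weil divisor and $N-\sum\lambda_iN_i$ is big, then
$V(K_X+N)\ra A/\idq$ is surjective.
\end{lemma}

\proof
Dividing by elements of $F$, we may assume $N_i\geq 0$. Let $A_1$ be the semilocal ring at the points of $\Spec(A/\idq)$.
Choose a divisor $B$ such that $V(B)$ surjects onto the finite $K'$-algebra $A_1/(s_i)$. Then $A/\idq^{[q]}$ is spanned
by the $V(B)\prod s_i^{\alpha_i}$ with $\alpha_i<\lceil\lambda_iq\rceil$. These lie in $V(B_q)$, where $B_q=B+\sum\lceil\lambda_iq\rceil N_i$.
For large $q$ the divisor $K_X+qN-B_q$ has a nonzero section, which is a unit in $A$. So $V(K_X+qN)$ surjects onto $A/\idq^{[q]}$.
Now apply $\Tr_q$, which maps $\idq^{[q]}$ into $\idq$.
\qed

\begin{corollary}
\label{adjoint birational}
If $N_1$ is generically finite and $N-nN_1$ is big, then $H^0(K_X+N)\neq 0$ and $K_X+N+N_1$ is birational.
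\end{corollary}

\proof
Choose $f_0,\ldots,f_n\in H^0(N_1)$ with algebraically independent ratios $g_i=f_i/f_0$. Apply the lemma with
$s_i=f_i-\tau_if_0$, $\idq=(s_1,\ldots,s_n)$ and $\lambda_i=1$. Since $A/\idq=F\otimes_{K(g)}K'$,
the space $H^0(K_X+N)$ spans $F$ over $K(g_1,\ldots,g_n)$. Both assertions follow.
\qed

\medskip
Next we choose a point. Let $t_1,\ldots,t_n\in F$ be a separating transcendence basis for the compositum $F\cdot K^{1/p^\infty}$ over $K^{1/p^\infty}$.
Let $\maxid\subset A$ be a maximal ideal containing the $t_i-\tau_i$, and $O=A_\maxid$.
The $t_i-\tau_i$ are regular parameters of $O$. Its residue field is separable algebraic over $F$, and purely inseparable of some finite degree $\delta$ over $K'$.
Write $\ord$ for the $\maxid$-adic order. Let $\bar K$ be an algebraic closure of $K'$. By the choice of the $t_i$,
the local ring $\bar O=(O\otimes_{K'}\bar K)_\red$ is regular with the same parameters. In particular, $O\subset\bar O$ preserves orders.

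Let $L$ be a big Weil divisor. For $\rho>0$, let $\idb(\rho)\subset O$ be the ideal generated by all $s\in V(dL)$, $d\geq 1$,
with $\ord(s)>\rho d$. Following \cite{AI}, we define the \emph{successive minima}
$$
\rho_j(L)=\inf\{\rho>0\mid\dim O/\idb(\rho)\geq j\},\qquad 1\leq j\leq n+1.
$$
They increase with $j$, and $\rho_{n+1}=\infty$. Taking powers of sections, one sees that $\rho_j(mL)=m\rho_j(L)$.

\begin{lemma}
\label{first minimum}
If $L$ is generically finite, then $\rho_1(L)\geq 1$. Hence $\rho_1(L)>0$ for every big $L$.
\end{lemma}

\proof
Choose $f_0,\ldots,f_n\in H^0(L)$ with algebraically independent ratios. There are $q$ and $c_i\in K'$ with
$s_i=f_i^q-c_if_0^q\in\maxid$. The ring $A/(s_1,\ldots,s_n)$ is finite over $K'$. In $\bar O$ the $s_i$ become $q$-th powers, so $\ord(s_i)\geq q$.
\qed

\begin{proposition}
\label{level constant}
Put $C_0=(n+1)(2n^2+2n+2)$. Suppose that $\rho_1(L)\geq 1$ and that $L-K_X$ is pseudoeffective. If $N-K_X-C_0L$ is big, then
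$N$ is birational and $V(N)\ra O/\maxid^2$ is surjective.
\end{proposition}

\proof
Taking powers of generators of $\idb(1/2)$, we find $d$ and $s_1,\ldots,s_n\in V(dL)$ of order greater than $d/2$ that generate an $\maxid$-primary ideal in $O$.
The pigeonhole principle gives
\begin{equation}
\label{pigeonhole}
\maxid^{(n+j-1)q}\subset(\maxid^j)^{[q]}.
\end{equation}
So Lemma \ref{jets} applies with $\idq=\maxid^2$ and $\lambda_i=2(n+1)/d$. Hence $V(N)\ra O/\maxid^2$ is surjective whenever $N-K_X-2n(n+1)L$ is big.
In particular $N_1=K_X+(2n^2+2n+1)L$ is generically finite. Since $C_0L-(n+1)N_1$ is pseudoeffective, Corollary \ref{adjoint birational} finishes the proof.
\qed

\section{Subvarieties of bounded degree}
\label{bounded degree}

We shall argue with sequences of counterexamples. Fix a nonprincipal ultrafilter on $\NN$; the words \emph{almost all} refer to it.
A sequence of numbers is \emph{bounded} if some constant bounds almost all of its terms. Otherwise it \emph{tends to infinity}.
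We suppress the index, and all assertions are meant for almost all indices. The letter $C$ denotes varying constants.
They depend neither on the index nor on the divisors $N$ that occur.

A sequence of pairs $(X,L)$ as in Section \ref{generic point} is \emph{admissible} if $n$ is constant, $p$ tends to infinity, $L-K_X$ is pseudoeffective,
and $\rho_1(L)\geq 1$. In this section and the next we fix such a sequence. The \emph{level} of a $\QQ$-divisor is
$$
\ell(N)=\inf\{d\in\QQ_{>0}\mid \text{$dL-N$ is big}\}.
$$
This is subadditive and positively homogeneous, and $\ell(K_X)\leq 1$.

Let $0\leq k\leq n$ be the integer such that $\rho_1,\ldots,\rho_k$ are bounded and $\rho_{k+1}$ tends to infinity. Put $c=n-k$.
Choose a constant $\rho>0$ exceeding $\rho_1,\ldots,\rho_k$, and integers $R<p$ tending to infinity with $R+n<\rho_{k+1}$.
Both $O/\idb(\rho)$ and $O/\idb(R+n)$ have dimension $k$. Choose a prime ideal $\idp\subset\maxid$ of $A$ with
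$\idb(\rho)\subset\idp O$ and $\dim O/\idp O=k$. Its residue field $E$ is the compositum of $F$ and $K'$, and has transcendence degree $k$ over each of them.
This is the function field of the subvariety we are going to study. Write $W(N)\subset E$ for the image of $V(N)$. We have
\begin{equation}
\label{vanishing}
s\in V(N),\quad\ord(s)>\rho\,\ell(N)\quad\Longrightarrow\quad s\in\idp,
\end{equation}
because some power of $s$ times a nonzero element of $F$ is then among the generators of $\idb(\rho)$.
Two divisors of bounded level will be used throughout:
$$
M_0=K_X+(C_0+1)L,\qquad M_1=K_X+(n+1)L+kM_0.
$$

\begin{lemma}
\label{transversal jets}
There is a part $u=(u_1,\ldots,u_k)$ of a regular system of parameters of $O$ such that $V(M_1)\ra O/(\maxid^R,u)$ is surjective.
\end{lemma}

\proof
By Proposition \ref{level constant}, the space $V(M_0)$ contains a regular system of parameters. Let the $u_j$ be general $K'$-linear combinations of these. Then
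$\idb(R+n)+(u)$ is $\maxid$-primary. Taking powers and general linear combinations of generators, we find $d$ and $s_1,\ldots,s_c\in V(dL)$ of order
greater than $(R+n)d$ such that $(s,u)$ is $\maxid$-primary in $O$. By (\ref{pigeonhole}), Lemma \ref{jets} applies to $\idq=(\maxid^R,u)$,
with weights $1/d$ for the $s_i$ and $1$ for the $u_j$.
\qed

\medskip
Let $\mu$ be the length of the local Artin ring $E\otimes_{K'}\bar K$.

\begin{proposition}
\label{separable}
There is a constant $e$ with $\dim_{K'}W(M_1)\leq e\delta$ and $\delta\leq e\mu$. Moreover, the extension $F\subset E$ is separable.
\end{proposition}

\proof
By (\ref{vanishing}) we have $V(M_1)\cap\maxid^j\subset\idp$ for some constant $j$. Let $e$ be the length of $O/\maxid^j$.
Then $V(M_1)\cap\idp$ has codimension at most $e\delta$ in $V(M_1)$, which is the first inequality.
By Lemma \ref{transversal jets}, the ring $O/(\idp,u,\maxid^R)$ has length at most $e$. Since $R>e$, Nakayama's Lemma gives
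$$
\length O/(\idp,u)\leq e.
$$
So $S=O/\idp O$ has multiplicity at most $e$. Its residue field is separable algebraic over $F$, whence the local ring $S\otimes_FF^{1/p}$
has the same multiplicity. Thus $E\otimes_FF^{1/p}$ has length at most $e<p$. This length is a power of $p$, so it equals one.
By MacLane's Criterion, $F\subset E$ is separable.

Now consider $\bar S=S\otimes_{K'}\bar K$. The multiplicity of the parameter ideal $(u)$ on $\bar S$ is $\delta$ times its multiplicity on $S$, hence at least $\delta$.
It is also $\mu$ times the multiplicity on $\bar S_\red$. The latter is at most $\length\bar S_\red/(u)\leq\length S/(u)\leq e$,
because $\maxid$ generates the maximal ideal of $\bar O$.
\qed

\medskip
Separability allows us to expand sections along $\idp$. After renumbering, $\tau_{c+1},\ldots,\tau_n$ is a separating transcendence basis of $E$ over $F$.
The Hasse derivatives $\partial^{[\alpha]}$, $\alpha\in\NN^c$, with respect to $\tau_1,\ldots,\tau_c$ extend to $K'$, and then $F$-linearly to $A$.
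They preserve each $V(N)$ and lower $\ord$ by at most $|\alpha|$. The Taylor expansion
$$
A_\idp\lra E[[w_1,\ldots,w_c]],\qquad s\longmapsto\sum_\alpha(\partial^{[\alpha]}s\bmod\idp)\,w^\alpha
$$
identifies the target with the completion of $A_\idp$. Indeed, both rings are regular of dimension $c$ with residue field $E$,
and the minimal polynomial of $\tau_i\bmod\idp$ over $F(\tau_{c+1},\ldots,\tau_n)$, evaluated at $\tau_i$, maps to a unit times $w_i$.
Note that \emph{all Taylor coefficients of $s\in V(N)$ lie in $W(N)$}.

Order the exponents by degree, and then lexicographically. The \emph{leading exponent} of $s\neq 0$ is the smallest one that occurs in its expansion.
If $\alpha$ is the leading exponent of $s\in V(N)$ and all $\alpha_i<p$, then differentiation yields elements of $V(N)$ with any leading exponent $\beta$
satisfying $\beta_i\leq\alpha_i$, and with the same leading coefficient.
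For an integer $\alpha\geq 0$, let $W_\alpha(N)$ be the space of all $\varphi\in E$ such that some $s\in V(N)$ has the expansion
$\varphi\cdot(w_1\cdots w_c)^\alpha+\text{higher terms}$. For $c=0$ this means $W_\alpha(N)=W(N)$. We have $W_0(N)=W(N)$ and
\begin{equation}
\label{rules}
W_\alpha(N)W_\beta(N')\subset W_{\alpha+\beta}(N+N'),\qquad W_\alpha(N)\subset W_\beta(N)\ \text{ for $\beta\leq\alpha<p$.}
\end{equation}
The form $\theta_E=\theta\wedge d\tau_{c+1}\wedge\ldots\wedge d\tau_n$ is nonzero of top degree on $E$, and defines maps $\Tr^E_q:E\ra E$.
Up to sign, $\theta\wedge d\tau_1\wedge\ldots\wedge d\tau_n$ equals $\theta_E\wedge dw_1\wedge\ldots\wedge dw_c$.
So the coefficient of $w^\beta$ in $\Tr_q(s)$ is obtained by applying $\Tr^E_q$ to the coefficient of $w^{q\beta}(w_1\cdots w_c)^{q-1}$ in $s$. This gives
\begin{equation}
\label{trace rule}
\Tr^E_q\big(W_{q\beta+q-1}(K_X+qN)\big)\subset W_\beta(K_X+N).
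\end{equation}

\begin{lemma}
\label{many exponents}
There are even integers $\gamma<p$ tending to infinity such that each $\alpha\in\{0,\ldots,\gamma\}^c$ is the leading exponent of an element of $V(M_1)$.
In particular $W_\gamma(M_1)\neq 0$.
\end{lemma}

\proof
For $c=0$ this only says $V(M_1)\neq 0$. Let $c\geq 1$. The symbolic power $\idp^{(R)}$ is contained in $\maxid^R$ (\cite{Nagata}, Theorem 38.3).
By Lemma \ref{transversal jets}, it follows that $V(M_1)\cap\idp^{(R)}$ has codimension at least $\delta R^c/c!$ in $V(M_1)$.
Each leading exponent of degree less than $R$ contributes at most $\dim W(M_1)\leq e\delta$ to this codimension. So there are at least $R^c/(e\,c!)$ such exponents.
At most $c\gamma R^{c-1}$ of them have an entry less than $\gamma$. If $\gamma$ is the largest even integer below $R/(c\,e\,c!)$, then some leading exponent has all entries between $\gamma$ and $p-1$.
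Now differentiate.
\qed

\begin{proposition}
\label{growth}
We have $\dim_{K'}W(N)\leq C\mu(1+\ell(N))^k$ for all Weil divisors $N$.
\end{proposition}

\proof
Put $j=\lceil 1+\ell(N)\rceil$ and $N'=N+jM_1$. For each $|\alpha|\leq j$, Lemma \ref{many exponents} gives a product $z_\alpha\in V(jM_1)$ with leading exponent $\alpha$.
The products of the $z_\alpha$ with lifts of a basis of $W(N)$ lie in $V(N')$, and are linearly independent modulo $\idp^{(j+1)}$.
On the other hand, if $s\in V(N')$ has $\ord(s)>\rho\,\ell(N')+j$, then (\ref{vanishing}) applies to all its derivatives of order at most $j$, so $s\in\idp^{(j+1)}$.
Since $\ell(N')\leq Cj$, we get
$$
\tbinom{j+c}{c}\dim W(N)\leq C\delta j^n.
$$
Now use $\delta\leq e\mu$.
\qed

\medskip
A \emph{model} is a normal $K'$-variety $G$ with function field $E$. We put $K_G=\dv(\theta_E)$. A subspace $U\subset E$ \emph{generates} a Cartier divisor $Q$
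if $U\O_G=\O_G(Q)$. Fix a birational divisor $M$ on $X$ of bounded level, for example $M_0$. Let $G_0$ be the normalization of the image of the map defined by $W(M)$.
This is a model on which $W(M)$ generates an ample divisor $T$. We also write $T$ for its pullback to any model dominating $G_0$.

Suppose $k\geq 1$. For a Weil divisor $Q$ on such a model, put
$$
\deg(Q)=(Q\cdot T^{k-1})/\mu,
$$
with intersection numbers over $K'$. By the projection formula, this is the degree of the pullback to the normalization of $(G\otimes_{K'}\bar K)_\red$.
It is an integer, and is positive for nonzero effective divisors on $G_0$. For a nonzero finite-dimensional subspace $U\subset E$, let $Z(U)$ be the smallest Weil divisor on $G_0$ with $U\subset H^0(Z(U))$.
If $U$ generates $Q$ on a model dominating $G_0$, then $\deg(Q)=\deg Z(U)$.

\begin{corollary}
\label{degree bound}
If $k\geq 1$, then $\deg Z(U)\leq C\ell(N)$ for all nonzero $U\subset W(N)$. In particular, $\deg(T)$ is bounded.
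\end{corollary}

\proof
Choose a model dominating $G_0$ on which $U$ generates a divisor $Q$. For $i,j\geq 1$, the space $U^iW(M)^j\subset W(iN+jM)$ generates $iQ+jT$ and defines a birational map.
Applying Proposition \ref{growth} to its powers, and using that $Q$ and $T$ are nef, we obtain
$$
kij^{k-1}(Q\cdot T^{k-1})\leq(iQ+jT)^k\leq C\mu\,(i\ell(N)+j\ell(M))^k.
$$
Divide by $ij^{k-1}$ and let $j/i$ tend to $\ell(N)$.
\qed

\section{Lifting adjoint sections}
\label{lifting}

The next result is our main tool. It adds the canonical class on a model and on $X$ simultaneously.
The only price is a drop in the exponent $\alpha$, and Lemma \ref{many exponents} provides a large supply of exponents.
For $k=0$ the only model is $\Spec(E)$, and all conditions on divisors on it are void.

\begin{proposition}
\label{lift}
Let $G$ be a model with an ample and globally generated divisor $H$. Let $N,N_0$ be Weil divisors on $X$, and $a\geq 1$, $2\leq\alpha<p$ be integers.
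Suppose that $U\subset W_\alpha(N)$ generates $\tilde Q$, and that $U_0\subset W(aN_0)$ generates $a\Delta$.
Let $Q\leq\tilde Q$ be a Cartier divisor with $Q-kH$ ample. Then there is a subspace
$$
U'\subset W_{\alpha-2}(K_X+N+N_0)\cap H^0(K_G+\lceil\Delta\rceil+Q)
$$
that generates $\O_G(K_G+\lceil\Delta\rceil+Q)$ at each point where $G$ is regular and the fractional part of $\Delta$ has simple normal crossing support.
\end{proposition}

\proof
First we check that $N$ is big. Since $\tilde Q$ is big, $U\subset W(N)$ has $k$ algebraically independent ratios. By differentiation, $V(N)$ also contains elements whose leading
exponents are the $c$ unit vectors. Together these give $n$ ratios that are algebraically independent over $K'$. So $N$ is big, and so is $N+N_0$.

Put $\Lambda=Q+\Delta$ and $\tilde\Lambda=\tilde Q+\Delta$. As $U^aU_0$ generates $a\tilde\Lambda$, there is an $l_0$ with
$$
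H^0(la\tilde\Lambda)=(U^aU_0)^{l-l_0}\,H^0(l_0a\tilde\Lambda)\qquad\text{for $l\geq l_0$.}
$$
The field $E$ is the fraction field of $A/\idp$, and $N+N_0$ is big. So for each large $j$ there is an $h\in E^\times$ with
$hH^0(l_0a\tilde\Lambda)\subset W(K_X+j(N+N_0))$. Fix $j$ and $h$ such that infinitely many $q$ are congruent to $j$ modulo $a$.
Let $q$ be a large such power, and $l=l_0+(q-j)/a$. Then
$$
hH^0(la\Lambda)\subset U^{q-j}\,U_0^{(q-j)/a}\,W(K_X+j(N+N_0)).
$$
By (\ref{rules}), each factor $U$ may be given any exponent between $0$ and $\alpha$. Hence the right side lies in $W_\beta(K_X+q(N+N_0))$ for every $0\leq\beta\leq(q-j)\alpha$.
We take $\beta=q(\alpha-2)+q-1$, and (\ref{trace rule}) gives
$$
\Tr^E_q\big(hH^0(la\Lambda)\big)\subset W_{\alpha-2}(K_X+N+N_0).
$$

The difference $la-q$ is independent of $q$. So there is an effective Cartier divisor $B_1$, independent of $q$, such that the Cartier divisor
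$Z_q=la\Lambda-\dv(h)-B_1$ has the form $K_G+q\Lambda-B$ with a fixed $B\geq 0$. We have $H^0(Z_q)\subset hH^0(la\Lambda)$, and define $U'=\Tr^E_q(H^0(Z_q))$.
Since $\Delta$ is nef, $\Lambda-iH$ is ample for $1\leq i\leq k$. Serre vanishing gives $H^i(G,\O_G(Z_q-qiH))=0$ for these $i$ and large $q$.
So the direct image of $\O_G(Z_q)$ under the $q$-th power Frobenius is $0$-regular with respect to $H$, hence globally generated (\cite{Lazarsfeld}, Theorem 1.8.5).
Now apply Lemma \ref{snc surjective}.
\qed

\medskip
Let $K''$ be the algebraic closure of $K'$ in $E$. It is purely inseparable over $K'$, and separably closed.

\begin{proposition}
\label{tame}
If $k\geq 1$, then $G_0$ is geometrically normal over $K''$.
\end{proposition}

\proof
Choose $0\neq\varphi\in W_2(M_1)$. Apply Proposition \ref{lift} on $G_0$, with $H=T$, $N_0=0$, $\Delta=0$, $U=\varphi W(M)^{k+1}$ and $Q=\tilde Q=(k+1)T-\dv(\varphi)$.
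It gives $K_{G_0}+Q=Z(U')$ for some $U'\subset W(K_X+M_1+(k+1)M)$. By Corollary \ref{degree bound}, the degree of $K_{G_0}+(k+1)T$ is bounded above.

Suppose $G_0$ is not geometrically normal. Let $\pi:Y\ra G_0$ be as in Lemma \ref{conductor}, and write $\pi^*K_{G_0}-K_Y\sim(p-1)D'$ as in Lemma \ref{height one}.
Compute degrees on the normalization of $(G_0\otimes_{K'}\bar K)_\red$, which dominates $Y$. Then $\deg(D')$ is a positive integer.
By Corollary \ref{adjoint birational}, the divisor $K_Y+(k+1)\pi^*T$ has a section. So $p-1\leq\deg(K_{G_0}+(k+1)T)$, a contradiction.
\qed

\medskip
Thus $\mu=[K'':K']$, and $\deg$ is the usual degree over $K''$. We can now pass to characteristic zero.
A \emph{sweeping rational curve} on a variety with function field $F$ is an embedding $F\subset\Omega(z)$ over the ground field,
where $\Omega$ is an algebraically closed field and $F\not\subset\Omega$. Geometrically, this is a rational curve through the generic point.

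\begin{proposition}
\label{good models}
Suppose $k\geq 1$, and let $\Sigma_0\subset G_0$ be a reduced divisor of bounded degree. Then there is a model $G\ra G_0$ that is smooth over $K''$,
with a very ample divisor $H$ and a simple normal crossing divisor $\Sigma=\sum P_j$, such that $\Sigma$ contains the exceptional locus and the preimage of $\Sigma_0$.
The number of components $P_j$ and all intersection numbers of $H,T,P_j$ over $K''$ are independent of the index. Moreover, one of the following holds:
\begin{enumerate}
\item For each rational constant $\epsilon>0$, the divisor $K_G+\epsilon T$ is big.
\item The variety $G$ contains a free rational curve of bounded $T$-degree.
\end{enumerate}
Case {\rm(ii)} holds if $G_0$ has a sweeping rational curve of bounded $T$-degree.
\end{proposition}

\proof
Choose $k+2$ general sections of $T$ over $K''$. They map $G_0$ finitely and birationally onto a geometrically integral hypersurface in $\PP^{k+1}$ of bounded degree.
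The first $k+1$ of them give a finite morphism $f:G_0\ra\PP^k$, and $f_*\Sigma_0$ has bounded degree.
The ultraproduct $K^*$ of the fields $K''$ is algebraically closed of characteristic zero. Our equations define an integral hypersurface over $K^*$, together with a divisor on it.
Let $G^*$ be a projective log resolution that is an isomorphism outside a simple normal crossing divisor, the latter containing the preimage of the given divisor.
Choose a very ample divisor on $G^*$.

Any finite collection of such data spreads out over a finitely generated subring of $K^*$. The inclusion of this subring comes from homomorphisms to almost all the fields $K''$.
Base change along these gives $G,H,\Sigma$, and the morphism from $G$ to the hypersurface factors over its normalization $G_0$.

If $K_{G^*}$ is pseudoeffective, then some multiple of $K_{G^*}+\epsilon T$ is linearly equivalent to $H$ plus an effective divisor. This spreads out and gives (i).
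Otherwise $G^*$ is uniruled by \cite{BDPP}. Then it contains a free rational curve (\cite{Kollar}, Theorem IV.1.9), which spreads out and gives (ii).
Finally, sweeping rational curves of bounded degree define a sweeping rational curve on $G^*$, over the ultraproduct of the fields $\Omega$. So $G^*$ is uniruled in this case.
\qed

\medskip
Iterating Proposition \ref{lift} transports positivity from $G$ to $X$:

\begin{proposition}
\label{iteration}
Let $G\ra G_0$ be a regular model. Suppose that a subspace of $W(aN_0)$ generates $a\Delta$, and that the fractional part of $\Delta$ has simple normal crossing support.
Let $\epsilon,\eta\geq 0$ be rational numbers such that $K_G+\lceil\Delta\rceil+(\epsilon-\eta)T$ is big. Then
$$
\Theta=K_X+N_0+\epsilon M+\tfrac{2}{\gamma}M_1
$$
is pseudoeffective. If $k\geq 1$, we also have $\eta\leq C\ell(\Theta)$.
\end{proposition}

\proof
Put $\Phi=K_G+\lceil\Delta\rceil$, and let $H$ be very ample on $G$. Write $Q\preceq(N,\alpha)$ if a subspace of $W_\alpha(N)$ generates a divisor $\tilde Q$ with $H^0(\tilde Q-Q)\neq 0$.
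This depends only on the linear equivalence class of $Q$. Proposition \ref{lift} says that for $Q-kH$ ample and $2\leq\alpha<p$,
$$
Q\preceq(N,\alpha)\quad\Longrightarrow\quad Q+\Phi\preceq(K_X+N+N_0,\alpha-2).
$$
Choose a multiple $r$ of $\gamma/2$ such that $r\epsilon$ and $r\eta$ are integers and $r\Phi+r(\epsilon-\eta)T$ has a section.
Choose $Q_0$ such that $Q_0+j\Phi-kH$ is ample for $0\leq j<r$. These choices may depend on the index.
As $T$ is big, we have $Q_0\preceq(N',0)$ for some multiple $N'$ of $M$.

Let $Q$ be the sum of $Q_0$ and a nonnegative multiple of $T$, and suppose $Q\preceq(N,0)$. Multiply by a nonzero element of $W_\gamma(M_1)$,
and apply the above implication $\gamma/2$ times. The exponent rises to $\gamma$ and returns to zero. Do this $2r/\gamma$ times, and then multiply by $W(M)^{r\epsilon}$.
The result is $Q+r\Phi+r\epsilon T\preceq(N+r\Theta,0)$, whence $Q+r\eta T\preceq(N+r\Theta,0)$. By induction,
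$$
Q_0+ir\eta T\preceq(N'+ir\Theta,0)\qquad\text{for all $i\geq 0$.}
$$
So all the divisors $N'+ir\Theta$ have sections, and $\Theta$ is pseudoeffective. For $k\geq 1$, Corollary \ref{degree bound} gives
$\deg(Q_0)+ir\eta\deg(T)\leq C\ell(N')+Cir\ell(\Theta)$. Divide by $ir$ and let $i$ grow, keeping the index fixed.
\qed

\section{Pseudoeffective canonical class}
\label{pseudoeffective}

So far $X$ was an arbitrary normal variety. We now bring in the assumptions on its canonical class.

\begin{lemma}
\label{inherits}
Let $(X,L)$ be an admissible sequence with $k\geq 1$. If $X$ has canonical singularities and $K_X$ is pseudoeffective, then $K_G$ is pseudoeffective for every regular model $G$.
\end{lemma}

\proof
The inclusion $F\subset E$ gives a dominant map $g:G\dashrightarrow X$, which is defined in codimension one. Let $v$ be the valuation of a prime divisor on $G$.
Counting transcendence degrees, we see that its restriction to $F$ is trivial or divisorial. In the second case it comes from a prime divisor on a normal birational model $\tilde X\ra X$
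(\cite{KM}, Lemma 2.45). If a form of top degree on $F$ is regular for the restricted valuation, then its product with $d\tau_{c+1}\wedge\ldots\wedge d\tau_n$ is regular for $v$, because the $\tau_i$ are constants on $G$.
Since $X$ has canonical singularities, this gives $K_G\geq g^*K_X$. Let $H$ be ample on $X$. For each rational $\epsilon>0$ some multiple of $K_X+\epsilon H$ has a section,
so the same holds for $K_G+\epsilon g^*H$.
\qed

\begin{theorem}
\label{effective birationality}
For each $n$ there are numbers $p_1,m_1$ with the following property. Let $X$ be a variety of dimension $n$ in characteristic $p>p_1$, with canonical singularities and
pseudoeffective $K_X$. Let $L_0$ be a big Weil divisor with $L_0-K_X$ pseudoeffective. Then $mL_0$ is birational for all $m\geq m_1$.
\end{theorem}

\proof
We may replace the ground field by $H^0(X,\O_X)$. By Proposition \ref{level constant}, it suffices to bound $\rho_1(L_0)$ away from zero for large $p$.
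Suppose there is a sequence for which $p$ and $m=\lceil 1/\rho_1(L_0)\rceil$ tend to infinity. Put $L=mL_0$. Then $1\leq\rho_1(L)\leq 2$, so $(X,L)$ is admissible with $k\geq 1$.

Put $N_0=K_X+L_0$ and $a=C_0m+1$. We have $\ell(K_X)\leq 1/m$ and $\ell(N_0)\leq 2/m$. By Proposition \ref{level constant}, the divisor $jN_0$ is birational for all $j\geq a$.
So we may define $G_0$ and $T$ by means of $M=aN_0$, which has bounded level. Put $\Delta=T/a$, and let $\Sigma_0\subset G_0$ be the support of its fractional part.

We claim that \emph{$\Sigma_0$ has bounded degree}. For a prime divisor $P\subset G_0$, let $\Delta_P$ be the coefficient of $\Delta$, and let $\sigma_P$ be the supremum of the coefficients
of the divisors $Z(W(jN_0))/j$, $j\geq a$. Any finitely many of these divisors are dominated by a single one, and all have degree at most $C/m$ by Corollary \ref{degree bound}.
So for each nonzero $f\in W(jN_0)$ with $a\leq j<3a$, we have
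$$
\sum_P\big(j\sigma_P+v_P(f)\big)\deg(P)\leq C,
$$
and all summands are nonnegative. Write $\{x\}$ for the fractional part of a real number. Using $-v_P(f)\leq a\Delta_P\leq a\sigma_P$ for $j=a$, and $v_P(f)\in\ZZ$ in general, we obtain
\begin{equation}
\label{two sums}
\sum_Pa(\sigma_P-\Delta_P)\deg(P)\leq C,\qquad\sum_P\Big(\frac{1}{2a}\sum_{j=a}^{3a-1}\{j\sigma_P\}\Big)\deg(P)\leq C.
\end{equation}
Let $P\subset\Sigma_0$. Then $\Delta_P$ has distance at least $1/a$ from $\ZZ$. So either $a(\sigma_P-\Delta_P)\geq 1/2$, or $\sigma_P$ has distance at least $1/(2a)$ from $\ZZ$.
In the second case, summing a geometric series gives $\sum_{j=a}^{3a-1}\cos(2\pi j\sigma_P)\leq a$. Since $1-\cos(2\pi x)\leq 2\pi\{x\}$, the average in (\ref{two sums}) is then at least $1/(4\pi)$.
The claim follows.

Take $G,H,P_j$ as in Proposition \ref{good models}. On $G$ we have
$$
\lceil\Delta\rceil=\tfrac{1}{a}T+\sum c_jP_j,\qquad 0\leq c_j<1.
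$$
This divisor is integral. So its intersection numbers with $H^{k-1}$, and for $k\geq 2$ with $T\cdot H^{k-2}$ and the $P_j\cdot H^{k-2}$, are bounded integers.
Hence they are independent of the index, for almost all indices. Let $a^\circ,c_j^\circ$ be the values of $a,c_j$ at one fixed such index.
For almost all indices, the divisor $B=\lceil\Delta\rceil-T/a^\circ-\sum c_j^\circ P_j$ then satisfies $B\cdot H^{k-1}=0$, and also $B^2\cdot H^{k-2}=0$ if $k\geq 2$.
By the Hodge Index Theorem, $B$ is numerically trivial.

Put $\eta=1/(2a^\circ)$, which is a constant. Since $T$ is big and $K_G$ is pseudoeffective by Lemma \ref{inherits}, the divisor $K_G+\lceil\Delta\rceil-\eta T$ is big.
Proposition \ref{iteration} with $\epsilon=0$ yields
$$
\eta\leq C\,\ell\big(K_X+N_0+\tfrac{2}{\gamma}M_1\big)\leq C\big(\tfrac{1}{m}+\tfrac{1}{\gamma}\big).
$$
But $m$ and $\gamma$ tend to infinity, a contradiction.
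\qed

\medskip
Given a sweeping rational curve $F\subset\Omega(z)$ on $X$, each nonzero $H^0(N)$ generates an invertible sheaf on $\PP^1_\Omega$.
We say that the curve has \emph{moving $L$-degree at most $b$} if for all $N=dL$ this sheaf has degree at most $bd$.
For a Cartier divisor $L$, one may take the usual degree for $b$.

\begin{theorem}
\label{no small curves}
For each $n$ and $b$ there is a number $p_2$ with the following property. Let $X$ be a variety of dimension $n$ in characteristic $p>p_2$, with canonical singularities and
pseudoeffective $K_X$. Let $L$ be a big Weil divisor with $L-K_X$ pseudoeffective. Then $X$ has no sweeping rational curve of moving $L$-degree at most $b$.
\end{theorem}

\proof
Take a sequence of counterexamples with $p$ tending to infinity and $K=H^0(X,\O_X)$. Replace $L,b$ by $m_1L,m_1b$. By Theorem \ref{effective birationality} and Lemma \ref{first minimum},
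the sequence becomes admissible. Taking powers, we see that each nonzero $H^0(N)$ generates a sheaf of degree at most $b\,\ell(N)$ on the curve.

After enlarging $\Omega$ and changing the coordinate, we may assume that the point $z=0$ maps to the generic point of $X$, and that the resulting embedding $F\ra\Omega$ extends to $E$.
We then have $K'\subset\Omega$, and obtain a local homomorphism $\psi:A_\idp\ra\Omega[z]_{(z)}$.
By Lemma \ref{many exponents} there are $s_1,\ldots,s_c\in V(M_1)$ with leading monomials $w_1^\gamma,\ldots,w_c^\gamma$. They lie in $\idp^\gamma A_\idp$ and generate a $\idp A_\idp$-primary ideal.
The $\psi(s_i)$ are sections of a sheaf of degree at most $b\,\ell(M_1)<\gamma$, and vanish to order at least $\gamma$ at $z=0$. So they are zero, and $\psi(\idp)=0$.

Hence $\psi$ induces an embedding $E\subset\Omega(z)$ whose image is not contained in $\Omega$. Thus $k\geq 1$, and $G_0$ has a sweeping rational curve of $T$-degree at most $b\,\ell(M)$.
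By Proposition \ref{good models}, a smooth model $G$ contains a free rational curve. This curve has nonnegative degree on all effective divisors and negative degree on $K_G$,
which contradicts Lemma \ref{inherits}.
\qed

\section{Geometric normality}
\label{normality}

We come to the inequality for inseparable coverings.

\begin{theorem}
\label{inequality}
For each $n,r\geq 1$ there is a number $p_3$ with the following property. Let $X$ be a variety of dimension $n$ in characteristic $p>p_3$, with canonical singularities and
pseudoeffective $K_X$. If $Y$ is normal and $\pi:Y\ra X$ has height one, then $rK_Y+\pi^*K_X$ is pseudoeffective.
\end{theorem}

\proof
Take a sequence of counterexamples with $p$ tending to infinity. Let $D$ be as in Lemma \ref{height one}, and put $\Xi=(r+1)K_X-rD$. This is an \emph{integral} divisor on $X$, and
$$
rK_Y\sim_\QQ\pi^*(\lambda\Xi-\lambda'K_X),\qquad\lambda=1-\tfrac{1}{p},\quad\lambda'=1-\tfrac{r+1}{p}.
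$$
Both $\lambda$ and $\lambda'$ lie between $1/2$ and $1$. As $rK_Y+\pi^*K_X$ is not pseudoeffective, neither is $\Xi$.
Choose an ample divisor $H$ with $H-\Xi$ big, and let $j\geq 0$ be the largest integer for which $L_0=H+j\Xi$ is big. Then $L_0-\Xi$ is big and $L_0+\Xi$ is not.
Put $L=L_0+K_X$. We have
\begin{align*}
\pi^*L-rK_Y&\sim_\QQ\pi^*\big(L_0-\lambda\Xi+(1+\lambda')K_X\big),\\
\pi^*L+2rK_Y&\sim_\QQ\pi^*\big(L_0+2\lambda\Xi-(2\lambda'-1)K_X\big).
\end{align*}
By convexity of the big cone, the first divisor is big and \emph{the second is not}. It follows that $\pi^*L-K_Y$ is big.

By Theorem \ref{effective birationality}, the divisor $L'=m_1\pi^*L$ is generically finite. Regard $Y$ as a variety over $H^0(Y,\O_Y)$.
By Lemma \ref{first minimum}, the sequence $(Y,L')$ is admissible. We apply Sections \ref{bounded degree} and \ref{lifting} to it, with $M=M_0$.
If $k\geq 1$, let $G$ be as in Proposition \ref{good models}, with $\Sigma_0=\emptyset$.

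Suppose we are in case (ii) of that proposition. The generic deformation of the free curve is a sweeping rational curve on $G$ of bounded $T$-degree.
The function field $E$ is generated by $K'$ and the function field of $Y$, and the latter is algebraic over that of $X$. So the curve induces a sweeping rational curve on $X$.
To bound its moving degree, let $f:G_0\ra\PP^k$ be a finite morphism over $K''$ with $f^*\O(1)=\O(T)$. Each effective Weil divisor $Z$ on $G_0$ satisfies $Z\leq f^*f_*Z\sim\deg(Z)T$.
By Corollary \ref{degree bound}, every nonzero $W(d\pi^*L)$ is therefore contained in $hH^0(d'T)$, for some $h\in E^\times$ and $d'\leq Cd$.
This space contains $H^0(X,dL)$. So the curve has bounded moving $L$-degree, contradicting Theorem \ref{no small curves}.

Hence we are in case (i), or $k=0$. Let $\epsilon>0$ be a rational constant. Proposition \ref{iteration}, with $N_0=0$, $\Delta=0$ and $\eta=0$, shows that
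$K_Y+\epsilon M+\frac{2}{\gamma}M_1$ is pseudoeffective. For small $\epsilon$, the divisor $\epsilon M+\frac{2}{\gamma}M_1$ has level less than $1/(2rm_1)$.
Then $K_Y+\frac{1}{2r}\pi^*L$ is big, a contradiction.
\qed

\begin{theorem}
\label{main}
For each $n\geq 1$ there is a number $p_0$ with the following property. Let $X$ be a variety of dimension $n$ over $K=H^0(X,\O_X)$, in characteristic $p>p_0$,
with canonical singularities and $K_X\equiv 0$. Then $X$ is geometrically normal. If $X$ is regular, this holds without any assumption on the degree of imperfection of $K$.
\end{theorem}

\proof
Let $p_0$ be the bound from Theorem \ref{inequality} for $r=1$. If $X$ is not geometrically normal, Lemma \ref{conductor} gives a covering $\pi:Y\ra X$ of height one
and a nonzero effective divisor $B$ with $K_Y\sim\pi^*K_X-B$. Then $2\pi^*K_X-B$ is pseudoeffective. But its intersection number with the $(n-1)$-th power of an ample divisor is negative, a contradiction.

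A regular $X$ over an arbitrary field descends to a finitely generated subfield. Regularity, the condition on $H^0$ and numerical triviality of $K_X$ descend as well, so the last assertion follows.
\qed

\begin{corollary}
\label{fibrations}
Let $f:X\ra B$ be a projective morphism of relative dimension $n$ with $\O_B=f_*(\O_X)$, between integral normal schemes of finite type over a perfect field of characteristic $p>p_0$.
If $X$ has canonical singularities and $K_X$ is numerically trivial on the generic fiber, then the fibers over a dense open set are geometrically normal.
\end{corollary}

\proof
The function field of $B$ has finite degree of imperfection, and the generic fiber satisfies the assumptions of Theorem \ref{main}.
Geometric normality spreads out, by generic flatness and \cite{EGA}, Th\'eor\`eme 12.2.4.
\qed

\medskip
We close with the application to tangent bundles. The reduction to foliations is standard, compare \cite{Langer 2015}.

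\begin{corollary}
\label{semistable}
Let $X$ be a smooth projective variety of dimension $n$ with $K_X\equiv 0$, over an algebraically closed field of characteristic $p>\max(p_0,4n^2)$.
Then the tangent bundle $\shT_X$ is slope semistable for every polarization.
\end{corollary}

\proof
Suppose the maximal destabilizing subsheaf $\shF\subset\shT_X$ has slope $s>0$. Then $\mu_{\max}(\Omega^1_X)\leq(n-1)s$.
Write $L_{\max}$ and $L_{\min}$ for the limits of the extremal slopes of iterated Frobenius pullbacks, divided by the corresponding power of $p$.
By \cite{Langer 2004}, Section 6, the invariant $L_{\min}$ is additive for tensor products, and a semistable sheaf of rank at most $n$ satisfies
$$
L_{\max}-L_{\min}\leq\tfrac{n-1}{p}\max(L_{\max}(\Omega^1_X),0).
$$
Applied to the Harder--Narasimhan quotients of $\Omega^1_X$, this gives $L_{\max}(\Omega^1_X)\leq 2ns$. Applied to $\shF$, it gives $L_{\min}(\shF)>s/2$.
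Hence $\shF\otimes\shF$ and $\Fr^*\shF$ have minimal slope greater than $s$, and admit no nonzero map to $\shT_X/\shF$. So $\shF$ is closed under brackets and $p$-th powers.

The quotient $Y=X/\shF$ is normal, and $Y\ra X^{(p)}$ has height one. By Theorem \ref{inequality}, the divisor $K_Y$ is pseudoeffective.
Its pullback to $X$ is $K_X-(p-1)c_1(\shF)$, by \cite{Ekedahl}, Corollary 3.4. This has negative degree, a contradiction.
\qed

\end{document}
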